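\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Mfd}{\operatorname{Mfd}}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Strong inflexibility and free loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
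Costoya, Mu\~noz and Viruel proved that a manifold is not strongly inflexible when its fundamental class survives in a dga with positive weight. We give a short proof of this criterion, which shows moreover that such a manifold is dominated by a product with a circle. They also asserted that the known simply-connected inflexible manifolds, with one possible exception, are not strongly inflexible. We show that this assertion is false: a simply-connected manifold is strongly inflexible if and only if its minimal model is inflexible. In particular, simply-connected strongly inflexible manifolds exist.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

All manifolds in this paper are oriented, closed and connected, and $\Mfd_N$ denotes those of dimension $N$. For $M',M\in\Mfd_N$, write $\deg(M',M)\subset\Z$ for the set of degrees of maps $M'\to M$. If this set contains a nonzero integer, $M'$ \emph{dominates} $M$. Following Crowley and L\"oh \cite{CL}, $M$ is \emph{inflexible} when $\deg(M,M)$ is finite, and \emph{strongly inflexible} when $\deg(M',M)$ is finite for each $M'\in\Mfd_N$.

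Positive simplicial volume implies both properties, but the simplicial volume of a simply-connected manifold is zero. Gromov asked whether all functorial seminorms on homology are trivial on simply-connected spaces \cite[5.35]{Gr}. For finite seminorms in degree $N\geq4$, a counterexample exists exactly when some simply-connected $N$-manifold is strongly inflexible \cite[Proposition 1.5]{CL}.

The natural candidates come from rational homotopy theory. Let $(\Lambda V,d)$ be a Sullivan algebra whose cohomology satisfies Poincar\'e duality in dimension $N$, with fundamental class $[\nu]$. A morphism to another such algebra has a rational degree, defined by its effect on $[\nu]$. The algebra is \emph{inflexible} if its endomorphisms all have degree $0$ or $\pm1$, and \emph{strongly inflexible} if the degrees of its morphisms to any fixed such algebra are bounded. Arkowitz and Lupton \cite{AL} found simply-connected manifolds with inflexible minimal model, and more examples followed \cite{Am,CMeV,CV,CL}.

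Costoya, Mu\~noz and Viruel \cite{CMV} state two main theorems on this problem. The first, \cite[Theorem A]{CMV}, is a criterion in terms of positive weights. We reprove it with a stronger conclusion.

\begin{thmx}[Theorem \ref{thm:criterion}]\label{thm:A}
Let $M\in\Mfd_N$, $N\geq2$, be nilpotent, with minimal model $(\Lambda V,d)$ and rational fundamental class $[\nu]\in H^N(\Lambda V,d)$. Let $\psi\colon(\Lambda V,d)\to(\cA,d)$ be a morphism to a simply-connected dga with positive weight, such that $[\psi(\nu)]\neq0$. Then $M$ is dominated by $S^1\times P$ for some $P\in\Mfd_{N-1}$, and $M$ is not strongly inflexible.
\end{thmx}

We do not need the assumptions of \cite{CMV} that $N\geq4$ and that $\cA$ has finite type. Nilpotency is implicit there (see Remark \ref{rem:nilpotent}).

The proof in \cite{CMV} truncates $\cA$, builds a weighted minimal model of the truncation, and realizes it by a finite complex. It then uses the theorem of Body, Mimura, Shiga and Sullivan on universal spaces \cite{BMSS} to turn rational maps into actual ones. Manin \cite{Man} has given another proof of the realization result behind this step, by induction over a Moore--Postnikov tower. Our proof requires none of these constructions. The weight defines a derivation, the derivation detects a cohomology class of the free loop space, and a cycle on which this class is nonzero gives a map $S^1\times P\to M$. The large degrees come from the circle. The whole argument is in Sections \ref{sec:weights} and \ref{sec:loops}.

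The second main theorem, \cite[Theorem B]{CMV}, lists all but one of the known inflexible Sullivan algebras. It asserts that neither they nor the manifolds they model are strongly inflexible. \emph{We give no proof of that statement, because it is false.} The following holds instead.

\begin{thmx}[Theorems \ref{thm:algebras} and \ref{thm:manifolds}]\label{thm:B}
Let $M\in\Mfd_N$, $N\geq2$, be simply-connected. The following are equivalent:
\begin{enumerate}[label={\rm(\roman*)}]
\item $M$ is strongly inflexible;
\item $M$ is not dominated by any product $S^1\times P$;
\item the minimal model of $M$ is strongly inflexible;
\item the minimal model of $M$ is inflexible.
\end{enumerate}
\end{thmx}

Thus the inflexible examples listed in \cite{CMV} are strongly inflexible. This disproves \cite[Conjecture 1.1]{CMV}, according to which no simply-connected manifold is strongly inflexible, and it answers Gromov's question for finite seminorms (Corollary \ref{cor:seminorm}). Since these results contradict a published theorem, in Section \ref{sec:AL} we check the Arkowitz--Lupton example a second time, by direct calculation. We also exhibit an identity that refutes the key step of \cite{CMV}, and locate a sign error there. Numbered references to \cite{CMV} are to the arXiv version.

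Several of our ingredients are known. The module $\Omega$ below is the dotted part of the dot algebra of \cite[Section 4]{CMV}. The derivation attached to a grading is a standard tool in cyclic homology \cite{Go}, and Kuribayashi, Naito, Wakatsuki and Yamaguchi \cite{KNWY} proved the closely related fact that spaces with positive weights are BV-exact. Our loop space condition is a form of the dilation condition of Seidel and Solomon \cite{SS}. Ganatra and Pomerleano \cite[Section 5]{GP} obtained dominations of $3$-manifolds from such a condition, by representing loop space cycles by manifolds. The duality between derivations and loop space homology in Proposition \ref{prop:duality} is due to F\'elix and Thomas \cite{FT}. The use of algebraic geometry to study morphisms of minimal models goes back to Sullivan \cite{Su}.

\section{Weights and derivations}\label{sec:weights}

A dga is a commutative, nonnegatively graded cochain algebra over $\Q$. Our reference for Sullivan models is \cite{FHT}. In this section $(\Lambda V,d)$ is a minimal Sullivan algebra of finite type with $V=V^{\geq2}$.

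\begin{definition}
A weight on a connected dga $\cA$ is a decomposition into graded subspaces $\cA=\bigoplus_{n\in\Z}{}_n\cA$ with $d({}_n\cA)\subset{}_n\cA$ and ${}_n\cA\cdot{}_m\cA\subset{}_{n+m}\cA$. It is positive if ${}_0\cA=\cA^0$ and ${}_n\cA=0$ for $n<0$.
\end{definition}

\begin{definition}
Given a dga morphism $\varphi\colon\Lambda V\to\cB$, a $\varphi$-derivation is a linear map $\theta\colon\Lambda V\to\cB$ of degree $0$ such that $\theta d=d\theta$ and $\theta(ab)=\theta(a)\varphi(b)+\varphi(a)\theta(b)$.
\end{definition}

All these derivations factor through the module of K\"ahler differentials
$$
\Omega=\Lambda V\otimes\dot V,
$$
the free $\Lambda V$-module on a copy $\dot V$ of $V$, with $|\dot v|=|v|$. We view it as a bimodule by the usual sign rule. Extend $v\mapsto\dot v$ to a derivation $\Lambda V\to\Omega$, $a\mapsto\dot a$, of degree $0$, and put
$$
d(a\dot v)=da\,\dot v+(-1)^{|a|}a\,(dv)^{\textstyle\cdot}.
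$$
Then $d\dot a=(da)^{\textstyle\cdot}$ for all $a$, since both sides are derivations that agree on $V$. Hence $d^2=0$ on $\Omega$, and a cocycle $\nu\in\Lambda V$ defines a class $[\dot\nu]\in H(\Omega)$.

\begin{lemma}\label{lem:derivation}
If $[\dot\nu]=0$, then $[\theta(\nu)]=0$ for every morphism $\varphi\colon\Lambda V\to\cB$ and every $\varphi$-derivation $\theta$.
\end{lemma}

\begin{proof}
Define $\lambda\colon\Omega\to\cB$ by $\lambda(a\dot v)=\varphi(a)\theta(v)$. The Leibniz rule gives $\lambda(\dot a)=\theta(a)$ for all $a$, and it follows that $\lambda d=d\lambda$. So $\dot\nu=dw$ implies $\theta(\nu)=d\lambda(w)$.
\end{proof}

\begin{corollary}\label{cor:weight}
Let $\nu\in\Lambda V$ be a cocycle of degree $N>0$, and let $\psi\colon\Lambda V\to\cA$ be a morphism to a dga with positive weight. If $[\psi(\nu)]\neq0$, then $[\dot\nu]\neq0$.
\end{corollary}

\begin{proof}
Let $E\colon\cA\to\cA$ be multiplication by $n$ on ${}_n\cA$. Then $E\psi$ is a $\psi$-derivation. As $E$ is injective on $H^N(\cA)=\bigoplus_{n>0}H^N({}_n\cA)$, we have $[E\psi(\nu)]\neq0$. Now apply Lemma \ref{lem:derivation}.
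\end{proof}

\section{Free loop spaces}\label{sec:loops}

Let $LX$ be the free loop space of $X$, and let $e\colon S^1\times LX\to X$ be the evaluation map. We use two classical results.

\begin{theorem}[\cite{VS,VB}]\label{thm:loopmodel}
Let $X$ be a simply-connected space of finite type with minimal model $(\Lambda V,d)$. Let $sV$ be a copy of $V$ with $|sv|=|v|-1$, and let $s$ be the derivation of $\Lambda(V\oplus sV)$ of degree $-1$ given by $v\mapsto sv$, $sv\mapsto0$. With the differential $Dv=dv$, $D(sv)=-s(dv)$, this algebra is a model of $LX$, and $s$ induces the operator on $H^*(LX;\Q)$ defined by rotation of loops. In particular, for a cocycle $a\in\Lambda V$,
$$
e^*[a]=1\times[a]\pm u\times[sa],
$$
where $u$ generates $H^1(S^1;\Z)$.
\end{theorem}

\begin{theorem}[{\cite[Th\'eor\`eme III.4]{Th}}]\label{thm:thom}
For any space $Y$, the classes $g_*[P]$, with $P\in\Mfd_n$ and $g\colon P\to Y$, span $H_n(Y;\Q)$.
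\end{theorem}

\begin{proposition}\label{prop:circle}
Let $M\in\Mfd_N$, $N\geq2$, be simply-connected, with minimal model $(\Lambda V,d)$ and fundamental class $[\nu]$. If $[\dot\nu]\neq0$, then some $S^1\times P$ dominates $M$, and $\deg(S^1\times P,M)$ is infinite.
\end{proposition}

\begin{proof}
The differential $D$ preserves word length in $sV$, so $\Lambda V\otimes sV$ is a direct summand of the complex $\Lambda(V\oplus sV)$. The bijection
$$
\Omega\to\Lambda V\otimes sV,\qquad a\dot v\mapsto(-1)^{|a|}a\,sv,
$$
anticommutes with the differentials and takes $\dot\nu$ to $s\nu$. Thus $[s\nu]\neq0$ in $H^{N-1}(LM;\Q)$.

By Theorem \ref{thm:thom}, there are $P\in\Mfd_{N-1}$ and $g\colon P\to LM$ such that $\langle g^*[s\nu],[P]\rangle\neq0$. Let $f=e\circ(\mathrm{id}\times g)\colon S^1\times P\to M$. Since $H^N(P;\Q)=0$, Theorem \ref{thm:loopmodel} gives $f^*[\nu]=\pm u\times g^*[s\nu]$, so $\deg f\neq0$. The map $(z,p)\mapsto f(z^k,p)$ has degree $k\deg f$ for each $k\in\Z$.
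\end{proof}

\begin{theorem}\label{thm:criterion}
Under the hypotheses of Theorem \ref{thm:A}, there is $P\in\Mfd_{N-1}$ such that $\deg(S^1\times P,M)$ is infinite.
\end{theorem}

\begin{proof}
For simply-connected $M$, combine Corollary \ref{cor:weight} and Proposition \ref{prop:circle}.

The nilpotent case reduces to this one. If $H^1(M;\Q)\neq0$, Poincar\'e duality makes $[\nu]$ a multiple of a class of degree $1$. Then $[\psi(\nu)]=0$, because $H^1(\cA)=0$, which contradicts the hypothesis. Hence $\pi_1(M)$ is a finitely generated nilpotent group with finite abelianization, and so it is finite. The universal covering $\widetilde M\to M$ is then a rational equivalence of nilpotent spaces, of nonzero degree. So $\widetilde M$ also satisfies the hypotheses, and we compose the maps $S^1\times P\to\widetilde M$ with the covering.
\end{proof}

\begin{remark}\label{rem:nilpotent}
The proof in \cite{CMV} rationalizes $M$, and the statement does need a restriction such as nilpotency. A product of two hyperbolic rational homology $3$-spheres has the minimal model of $S^3\times S^3$, which has a positive weight. Yet it is strongly inflexible, since its simplicial volume is positive.
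\end{remark}

\section{Inflexible Sullivan algebras}\label{sec:inflexible}

We now show that the class $[\dot\nu]$ decides strong inflexibility completely. Throughout this section, $(\Lambda V,d)$ is minimal of finite type with $V=V^{\geq2}$, and its cohomology satisfies Poincar\'e duality in dimension $N\geq2$, with fundamental class $[\nu]$.

Put $U=V^{\leq N}$, and choose a basis $v_1,\dots,v_m$ of $U$ in order of nondecreasing degree. By minimality, $dv_i\in\Lambda(v_1,\dots,v_{i-1})$. So $\Lambda U$ is a sub-dga, and it contains every element of degree at most $N$.

\begin{proposition}\label{prop:finite}
Suppose that $[\dot\nu]=0$. Let $\cB$ be a dga whose cohomology is finite-dimensional in each degree. Then $[\varphi(\nu)]\in H^N(\cB)$ takes finitely many values as $\varphi$ ranges over the dga morphisms $\Lambda V\to\cB$.
\end{proposition}

\begin{proof}
It suffices to consider morphisms $\Lambda U\to\cB$. A primitive of $\dot\nu$ has degree $N-1$, so it lies in $\Lambda U\otimes\dot U$. Hence Lemma \ref{lem:derivation} applies to $\Lambda U$.

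We first find finite-dimensional subspaces $S_i\subset\cB^{|v_i|}$ such that every $\varphi$ is homotopic to a morphism sending each $v_i$ into $S_i$. Suppose that $S_1,\dots,S_{i-1}$ have been chosen and that $\varphi(v_j)\in S_j$ for $j<i$. Then $\varphi(dv_i)$ lies in a finite-dimensional space $T_i$ that does not depend on $\varphi$. Choose $S_i$ to contain a primitive of each coboundary in $T_i$ and a representative of each class in $H^{|v_i|}(\cB)$. Then $\varphi(v_i)=c+db$ with $c\in S_i$ and $b\in\cB$. Consider the homotopy $\Lambda(v_1,\dots,v_i)\to\cB\otimes\Lambda(t,dt)$ given by
$$
v_j\mapsto\varphi(v_j)\quad(j<i),\qquad v_i\mapsto\varphi(v_i)-d(tb).
$$
Evaluation at $t=0$ is a surjective quasi-isomorphism. By the lifting lemma for relative Sullivan algebras \cite[Section 14]{FHT}, this homotopy extends to a homotopy on $\Lambda U$ starting at $\varphi$. Its other end sends $v_j$ into $S_j$ for all $j\leq i$, which completes the induction. Homotopies do not change $[\varphi(\nu)]$.

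Now let $Z\subset\prod_i(S_i\otimes\C)$ be the set of tuples $(\varphi(v_i))_i$ that define dga morphisms $\varphi\colon\Lambda U\to\cB\otimes\C$. It is an algebraic set, with equations $d\varphi(v_i)=\varphi(dv_i)$. The map
$$
\kappa\colon Z\to H^N(\cB)\otimes\C,\qquad\kappa(\varphi)=[\varphi(\nu)],
$$
is polynomial. If $\varphi_t$ is a smooth path in $Z$, then $\theta_t=\frac{\partial}{\partial t}\varphi_t$ is a $\varphi_t$-derivation, so Lemma \ref{lem:derivation} gives
$$
\tfrac{\partial}{\partial t}\kappa(\varphi_t)=[\theta_t(\nu)]=0.
$$
The smooth points of an irreducible complex variety form a dense connected manifold. Therefore $\kappa$ is constant on each of the finitely many irreducible components of $Z$.
\end{proof}

\begin{proposition}\label{prop:duality}
If $[\dot\nu]\neq0$, then $\Lambda V$ has an endomorphism of degree $2^k$ for some integer $k>0$.
\end{proposition}

\begin{proof}
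We first construct a derivation. Let $\int\colon\Lambda V\to\Q$ be a linear form that vanishes on coboundaries and in degrees other than $N$, with $\int\nu=1$. Poincar\'e duality says that
$$
\Lambda V\to\Hom_\Q(\Lambda V,\Q),\qquad a\mapsto\big(b\mapsto\textstyle\int ab\big),
$$
is a quasi-isomorphism of $\Lambda V$-modules, of degree $-N$. The module $\Omega$ is semifree, since $d\dot v\in\Lambda V\otimes\dot V^{<|v|}$. So $\Hom_{\Lambda V}(\Omega,-)$ preserves quasi-isomorphisms \cite[Section 6]{FHT}, and
$$
\Hom_{\Lambda V}(\Omega,\Lambda V)\to\Hom_\Q(\Omega,\Q),\qquad\lambda\mapsto\textstyle\int\circ\,\lambda,
$$
is a quasi-isomorphism. Thus every linear form on $H^N(\Omega)$ is induced by $\int\circ\,\lambda$ for some $\Lambda V$-linear chain map $\lambda\colon\Omega\to\Lambda V$ of degree $0$. Choose a form with value $1$ on $[\dot\nu]$. Then $\theta(a)=\lambda(\dot a)$ is an $\mathrm{id}$-derivation with $[\theta(\nu)]=[\nu]$. It preserves $\Lambda U$, because it has degree $0$.

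Next we turn $\theta$ into a grading. For $\mu\in\Qbar$, let $G_\mu$ be the generalized $\mu$-eigenspace of $\theta$ in $\Lambda U\otimes\Qbar$. Then $dG_\mu\subset G_\mu$, and $G_\mu G_{\mu'}\subset G_{\mu+\mu'}$ by the Leibniz rule. Let $\tau\colon\Qbar\to\Q$ be the normalized trace, which sends a number to the average of its Galois conjugates. It is additive and Galois invariant, and $\tau(1)=1$. For $r\in\Q$, the sum of the $G_\mu$ with $\tau(\mu)=r$ is Galois stable, so it equals $C_r\otimes\Qbar$ for a graded subspace $C_r\subset\Lambda U$. We obtain
$$
\Lambda U=\bigoplus_{r\in\Q}C_r,\qquad dC_r\subset C_r,\qquad C_rC_{r'}\subset C_{r+r'}.
$$
Since $\Lambda U$ is finitely generated, there is an integer $k>0$ such that $kr\in\Z$ whenever $C_r\neq0$. Let $\varphi$ be the dga automorphism of $\Lambda U$ that multiplies $C_r$ by $2^{kr}$.

As $\theta$ is the identity on $H^N(\Lambda V)$, the components of $\nu$ in $G_\mu$ with $\mu\neq1$ are exact in $\Lambda V\otimes\Qbar$. Hence $[\varphi(\nu)]=2^k[\nu]$ in $H^N(\Lambda V)$. Finally, extend $\varphi\colon\Lambda U\to\Lambda V$ over the remaining generators $v$, in order of degree. This is possible because each $\varphi(dv)$ is a cocycle of degree greater than $N$, and is therefore exact.
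\end{proof}

\begin{theorem}\label{thm:algebras}
The algebra $(\Lambda V,d)$ is inflexible if and only if it is strongly inflexible, and this happens if and only if $[\dot\nu]=0$.
\end{theorem}

\begin{proof}
If $[\dot\nu]=0$, then $\Lambda V$ is strongly inflexible by Proposition \ref{prop:finite}. By the same proposition, the degrees of its endomorphisms form a finite set. This set is closed under multiplication, so it lies in $\{0,\pm1\}$. If $[\dot\nu]\neq0$, the powers of the endomorphism in Proposition \ref{prop:duality} show that $\Lambda V$ has neither property.
\end{proof}

\begin{theorem}\label{thm:manifolds}
Let $M\in\Mfd_N$ be simply-connected with minimal model $(\Lambda V,d)$. Each of the conditions {\rm(i)} and {\rm(ii)} of Theorem \ref{thm:B} is equivalent to $[\dot\nu]=0$.
\end{theorem}

\begin{proof}
Suppose that $[\dot\nu]=0$, and fix $M'\in\Mfd_N$. A map $f\colon M'\to M$ induces a morphism $\Lambda V\to A_{PL}(M)\to A_{PL}(M')$ that takes $[\nu]$ to $\deg f$ times the fundamental class of $M'$. By Proposition \ref{prop:finite} with $\cB=A_{PL}(M')$, only finitely many degrees occur, so (i) holds. Condition (i) implies (ii), since a map from $S^1\times P$ can be precomposed with self-maps of any degree. Finally, (ii) implies $[\dot\nu]=0$ by Proposition \ref{prop:circle}.
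\end{proof}

\section{The Arkowitz--Lupton example}\label{sec:AL}

The first algebra listed in \cite[Theorem B]{CMV} is the following.

\begin{definition}[{\cite[Example 5.1]{AL}}]
Let $\cM=\Lambda(x_1,x_2,y_1,y_2,y_3,z)$, with generators of degrees $8,10,33,35,37,119$ and differential
$$
dx_i=0,\quad dy_1=x_1^3x_2,\quad dy_2=x_1^2x_2^2,\quad dy_3=x_1x_2^3,\quad dz=P_0+P_1.
$$
Here $P_0=x_1^{15}+x_2^{12}$ and $P_1=x_1^4\gamma$, where
\begin{gather*}
\alpha=x_1y_2-x_2y_1,\qquad\beta=x_1y_3-x_2y_2,\\
\gamma=\alpha\beta=x_1^2y_2y_3-x_1x_2y_1y_3+x_2^2y_1y_2.
\end{gather*}
\end{definition}

This is the minimal model of a simply-connected manifold of dimension $208$, and $\nu=x_1^{26}$ represents a fundamental class \cite{AL,CL}. The algebra is inflexible \cite{AL}, so Theorem \ref{thm:B} applies. The proof below uses neither this inflexibility nor Proposition \ref{prop:duality}.

Note that $\alpha$ and $\beta$ are cocycles of odd degree, so that $\gamma^2=0$ and $\gamma\dot\gamma=0$. Define elements of $\Omega$ by
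\begin{gather*}
W=\dot y_2\beta+\alpha\dot y_3,\qquad W'=\dot y_1\beta+\alpha\dot y_2,\\
F=x_1W-(3x_1y_2y_3-x_2y_1y_3)\dot x_1-(2x_1y_1y_3-5x_2y_1y_2)\dot x_2,
\end{gather*}
and put $X=x_1^{15}\dot\gamma$, $T=x_1^{14}\gamma\dot x_1$ and $T'=x_2^{11}\gamma\dot x_2$. Lemma \ref{lem:identity}, at the end of the section, shows that $dF=0$, that $\gamma F=0$, and that
\begin{equation}\label{eq:key}
X=P_0F+5T-5T'-d\big(x_1^{12}y_1W'+x_2^9y_3W\big).
\end{equation}

\begin{theorem}\label{thm:AL}
The algebra $\cM$ satisfies $[\dot\nu]=0$. Hence $\cM$ is strongly inflexible, and so is every simply-connected manifold with minimal model $\cM$.
\end{theorem}

\begin{proof}
Let $Y=x_1^{25}\dot x_1$, so that $\dot\nu=26Y$. We have
$$
d\dot z=15x_1^{14}\dot x_1+12x_2^{11}\dot x_2+4x_1^3\gamma\dot x_1+x_1^4\dot\gamma,
$$
and therefore
\begin{align*}
d(x_1^{10}z\dot x_1)&=Y+T+x_1^{10}x_2^{12}\dot x_1,&
d(\gamma\dot z)&=15T+12T',\\
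d(x_1^{11}\dot z)&=15Y+4T+X+12x_1^{11}x_2^{11}\dot x_2,&
d(zF)&=P_0F.
\end{align*}
The terms $x_1^{10}x_2^{12}\dot x_1$ and $x_1^{11}x_2^{11}\dot x_2$ are exact, being products of $dy_1$ with cocycles. So the left column gives $[Y]=-[T]$ and $[X]=11[T]$. The right column and \eqref{eq:key} give
$$
[X]=5[T]-5[T']=\tfrac{45}{4}[T].
$$
Since $11\neq\frac{45}{4}$, we get $[T]=0$, and hence $[Y]=0$. The last assertion follows from Proposition \ref{prop:finite}, as in the proof of Theorem \ref{thm:manifolds}.
\end{proof}

\begin{corollary}\label{cor:seminorm}
There is a finite functorial seminorm on $H_{208}(-;\R)$ that is nonzero on the fundamental class of a simply-connected manifold.
\end{corollary}

\begin{proof}
Take a manifold $M$ as in Theorem \ref{thm:AL}, with cohomological fundamental class $\eta$. For a space $K$ and $\xi\in H_{208}(K;\R)$, set
$$
\|\xi\|=\sup\big\{|\langle f^*\eta,\xi\rangle|\ :\ f\colon K\to M\big\}.
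$$
This is a seminorm that is not increased by continuous maps, and $\|[M]\|\geq1$. Strong inflexibility makes it finite on each class $g_*[M']$ with $M'\in\Mfd_{208}$. These classes span $H_{208}(K;\R)$ by Theorem \ref{thm:thom}.
\end{proof}

\begin{remark}
The proof of \cite[Theorem 5.2]{CMV} rests on the claim that, in the dot algebra of $\Lambda(x_1,x_2,y_1,y_2,y_3)$, the element $X$ does not lie in the ideal $(P_0,\dot P_0,P_1)$ modulo coboundaries. But $\gamma\dot P_0=15T+12T'$ and $T=x_1^{10}P_1\dot x_1$, so \eqref{eq:key} reads
$$
X=P_0F-\tfrac{5}{12}\gamma\dot P_0+\tfrac{45}{4}x_1^{10}P_1\dot x_1-d\big(x_1^{12}y_1W'+x_2^9y_3W\big).
$$
No term involves $z$ or $\dot z$, so the claim fails. In that proof, the expansion substituted for $\dot\gamma$ in the equation ``$X=Y+d\eta$'' is that of $\beta\dot\alpha+\alpha\dot\beta$. The correct value is $\dot\alpha\beta+\alpha\dot\beta$, and $\beta\dot\alpha=-\dot\alpha\beta$. The other examples in \cite{CMV} are treated by analogy with this calculation or by reduction to it.
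\end{remark}

It remains to verify the properties of $F$.

\begin{lemma}\label{lem:identity}
We have $\gamma F=0$ and $dF=0$, and \eqref{eq:key} holds.
\end{lemma}

\begin{proof}
The first equality follows from $\gamma\alpha=\gamma\beta=\gamma y_iy_j=0$. For the others, start from
\begin{gather*}
d\dot y_1=3x_1^2x_2\dot x_1+x_1^3\dot x_2,\qquad d\dot y_2=2x_1x_2^2\dot x_1+2x_1^2x_2\dot x_2,\\
d\dot y_3=x_2^3\dot x_1+3x_1x_2^2\dot x_2.
\end{gather*}
These give
\begin{align*}
dW&=(2x_1x_2^2\beta-x_2^3\alpha)\dot x_1+(2x_1^2x_2\beta-3x_1x_2^2\alpha)\dot x_2,\\
dW'&=(3x_1^2x_2\beta-2x_1x_2^2\alpha)\dot x_1+(x_1^3\beta-2x_1^2x_2\alpha)\dot x_2.
\end{align*}
Since $d(y_1y_2)=x_1^2x_2\alpha$, $d(y_2y_3)=x_1x_2^2\beta$ and $d(y_1y_3)=x_1^2x_2\beta+x_1x_2^2\alpha$, we have
$$
x_1\,dW=d(3x_1y_2y_3-x_2y_1y_3)\,\dot x_1+d(2x_1y_1y_3-5x_2y_1y_2)\,\dot x_2,
$$
that is, $dF=0$.

Next, $y_3\alpha=x_2y_1y_3-x_1y_2y_3$ and $y_3\beta=x_2y_2y_3$, so
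$$
y_3\,dW=x_2^3(3x_1y_2y_3-x_2y_1y_3)\dot x_1+(5x_1^2x_2^2y_2y_3-3x_1x_2^3y_1y_3)\dot x_2.
$$
As $d(y_3W)=x_1x_2^3W-y_3\,dW$, it follows that
\begin{equation}\label{eq:one}
x_2^3F=5x_2^2\gamma\dot x_2+d(y_3W).
\end{equation}
Similarly, $y_1\alpha=x_1y_1y_2$ and $y_1\beta=x_1y_1y_3-x_2y_1y_2$, so
$$
y_1\,dW'=(3x_1^3x_2y_1y_3-5x_1^2x_2^2y_1y_2)\dot x_1+x_1^3(x_1y_1y_3-3x_2y_1y_2)\dot x_2.
$$
Expanding $\dot\gamma=\dot\alpha\beta+\alpha\dot\beta$ gives
\begin{align*}
\dot\gamma&=x_1W-x_2W'+(2x_1y_2y_3-x_2y_1y_3)\dot x_1-(x_1y_1y_3-2x_2y_1y_2)\dot x_2,\\
\dot\gamma-F&=-x_2W'+(5x_1y_2y_3-2x_2y_1y_3)\dot x_1+(x_1y_1y_3-3x_2y_1y_2)\dot x_2.
\end{align*}
As $d(y_1W')=x_1^3x_2W'-y_1\,dW'$, it follows that
\begin{equation}\label{eq:two}
x_1^3(\dot\gamma-F)=5x_1^2\gamma\dot x_1-d(y_1W').
\end{equation}
Subtracting $x_2^9$ times \eqref{eq:one} from $x_1^{12}$ times \eqref{eq:two} yields \eqref{eq:key}.
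\end{proof}

\end{document}
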